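\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\E}{\mathrm{E}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bo}{\beta_o}

\title{On the ferromagnetic Potts model below the order--disorder threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the ferromagnetic $q$-color Potts model on graphs of maximum degree $\Delta$. On the random $\Delta$-regular graph the model orders at an explicit inverse temperature $\bo(q,\Delta)$, which lies above the uniqueness threshold of the tree. Above $\bo$, approximating the partition function is known to be \#BIS-hard.

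We show that no graph orders earlier than the random one. For all $q,\Delta\ge3$ and $\beta<\bo$, the correlation matrix of the model has bounded norm, uniformly over all graphs of maximum degree $\Delta$. In particular $\bo(q,2d)$ is a lower bound for the critical point of $\Z^d$. The proof dominates the Potts model by an integer-valued height function, which is confined to the origin exactly when $\beta<\bo$.

We also obtain a deterministic polynomial-time approximation scheme for all $q,\Delta\ge 3$ and all $\beta<\bo$ on subgraphs of vertex-transitive graphs of degree $\Delta$ and on graphs of large girth. On arbitrary graphs our scheme works for $\beta<\bo-8/\Delta$. We conjecture that the remaining window, of relative width $O(1/\log q)$, is tractable too.
\end{abstract}

\section{Introduction}

\subsection{Approximating the Potts partition function}

The ferromagnetic Potts model gives a coloring of the vertices of a graph with $q$ colors the weight $e^{\beta m}$, where $m$ is the number of monochromatic edges and $\beta>0$. It is the basic example of a spin system with a first-order phase transition. Approximating its partition function is among the main problems of approximate counting whose threshold on bounded-degree graphs is not known.

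For independent sets the threshold is known. Mossel, Weitz and Wormald~\cite{MWW} studied the expected weight of the configurations with prescribed densities on a random regular bipartite graph. They related the maximizers of this first moment to Gibbs measures on the tree, and they conjectured that the problem becomes hard when the symmetric point ceases to be the maximizer. Together with Weitz's algorithm~\cite{W06}, the work of Sly and Sun~\cite{Sly,SS} confirmed this.

The same criterion can be applied to the Potts model on the random $\Delta$-regular graph. For $q\ge3$ it gives the \emph{order--disorder threshold}
\[
\bo=\bo(q,\Delta)=\log\frac{q-2}{(q-1)^{1-2/\Delta}-1}.
\]
Galanis, \v{S}tefankovi\v{c}, Vigoda and Yang~\cite{GSVY} proved that for $\beta>\bo$ one color dominates on the random graph, and that approximating the partition function on graphs of maximum degree $\Delta$ is then \#BIS-hard. This leaves two questions about $\beta<\bo$. Can some other graph of maximum degree $\Delta$ already be ordered there? Is the partition function easy to approximate there? We settle the first question and a large part of the second.

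\subsection{Our results}

Our main result is that the random regular graph is the first to order.

\begin{theorem}\label{thm:simple}
Let $q,\Delta\ge3$ and $\beta<\bo(q,\Delta)$. There is a constant $K$ such that on every graph with $n$ vertices and maximum degree at most $\Delta$, the number of vertices of any given color has variance at most $Kn$.
\end{theorem}

The threshold cannot be improved, since for $\beta>\bo$ the variance on the random regular graph is of order $n^2$ by~\cite{GSVY}. Our second result is algorithmic.

\begin{theorem}\label{thm:algsimple}
Let $q,\Delta\ge3$. For every $\beta<\bo$ there is a deterministic fully polynomial approximation scheme for the partition function on subgraphs of vertex-transitive graphs of degree $\Delta$, and on graphs of maximum degree $\Delta$ and sufficiently large constant girth. For $\beta<\bo-8/\Delta$ there is such a scheme on all graphs of maximum degree $\Delta$.
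\end{theorem}

Sharper statements are given in Section~\ref{sec:main}.

\subsection{Computational complexity of the ferromagnetic Potts model}

For $q=2$ there is a randomized approximation scheme at every temperature~\cite{JS}. For $q\ge3$ the problem on general graphs is \#BIS-hard~\cite{GJ}. The earlier algorithms for bounded degree are easiest to compare when $q$ is large, so that $\bo\approx(2\log q)/\Delta$.

Markov chain methods~\cite{BGP} and zero-freeness~\cite{CDKPR} reach about $(\log q)/\Delta$. Borgs, Chayes, Helmuth, Perkins and Tetali~\cite{BCHPT} reach $(3\log q)/(2\Delta)$ when $q$ is large in terms of $\Delta$. Carlson et al.~\cite{CDFKPY} reach $(1-\eps)\bo$ when $\Delta$ is large and $q$ is large in terms of $\Delta$. There are further algorithms for expanders with $q$ large~\cite{HJP}, and under spectral or girth assumptions~\cite{Nar}. For general $q$, even tractability on all graphs up to the smaller tree uniqueness threshold is described as a prediction in the recent paper of Blanca, Gheissari, Park and Zhang~\cite{BGPZ}, who treat random regular graphs.

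On arbitrary graphs, Theorem~\ref{thm:algsimple} reaches $(1-4/\log(q-1))\bo$ for every $\Delta\ge3$, with no relation between $q$ and $\Delta$. For fixed $\Delta$ our method leaves a gap of only $O(q^{-1/\Delta})$. On the two special classes there is no gap, for any $q\ge3$. We do not close the gap on arbitrary graphs, and for small $q$ our algorithm for arbitrary graphs says little.

\begin{conjecture}\label{conj}
For all $q,\Delta\ge3$ and $\beta<\bo(q,\Delta)$ there is a fully polynomial approximation scheme on all graphs of maximum degree $\Delta$.
\end{conjecture}

We bound the spectral norm of the correlation matrix on every graph. By Propositions~\ref{prop:tails} and~\ref{prop:zeros}, a bound on its largest row sum would prove the conjecture.

\subsection{Our result and the Bethe prediction}

The value $\bo$ is the transition point predicted by the Bethe approximation, which is known to be exact on regular graphs that are locally tree-like~\cite{DMSS,BBC}. For the Ising model it is classical that the Bethe critical point is a bound for every graph of the same degree. We obtain the corresponding statement for the Potts model, with no assumption on short cycles or expansion.

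In particular the critical point of $\Z^d$ is at least $\bo(q,2d)$ (Corollary~\ref{cor:Zd}). For $d=2$ this bound is $\log(1+\sqrt{q-1})$, while the true value is $\log(1+\sqrt q)$. For $d\to\infty$ it is asymptotically exact by the work of Biskup and Chayes~\cite{BC}.

\subsection{Uniqueness, coexistence and ordering}

The tree has several Gibbs measures as soon as $\beta$ exceeds a value $\beta_u$ that is strictly smaller than $\bo$~\cite{Hag,GSVY}. For $\beta_u<\beta<\bo$ a monochromatic boundary orders the root of a tree of any depth. Hence no argument that is valid under all boundary conditions can prove our results. The ordered phase exists in this range, and one has to show that a finite graph never chooses it.

Accordingly, we only ever delete vertices and edges, and we never fix the color of a vertex. This is also why our algorithms do not stop at $\beta_u$.

\subsection{Proof technique}

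We replace the partition function by its first moment, a quantity studied for independent sets at fixed densities in~\cite{MWW}. We do this for all colors but two. In~\cite{MWW} a second moment calculation shows that the replacement is accurate on a random graph. Here it is not accurate, but on every graph its error is monotone (Lemma~\ref{lem:first}), and the error works against ordering. The version in which one color is kept is the rank two approximation of Bencs, Borb\'enyi and Csikv\'ari~\cite{BBC}. It is an Ising model whose field changes sign at $\bo$.

The main new step runs this replacement backwards. At $\bo$ the first moment has a symmetry that exchanges one color with the union of the others. Guided by it, we split each of the two remaining colors into infinitely many colors of geometrically decreasing weight. The error is again monotone, and this time it favors ordering. The resulting spins can be indexed by the integers, and the interaction then depends only on the difference of neighboring spins. This height function is confined by a potential whose slope is positive exactly when $\beta<\bo$. Its second moment is bounded by a Fourier positivity argument of a kind that is familiar for integer-valued Gaussian fields~\cite{FP,RSD}.

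For the algorithms we show that random-cluster components have exponential tails, and that this excludes complex zeros near $[0,\beta]$. The latter induction is in the spirit of~\cite{LSS,ShaoShi}, but it needs information only about subgraphs and not about pinnings. The interpolation method~\cite{Bar,PR} then gives the approximation scheme.

\section{Preliminaries and statements of results}

\subsection{The Potts and random-cluster models}

Throughout, $q\ge3$ and $\Delta\ge3$ are integers and $G=(V,E)$ is a finite simple graph of maximum degree at most $\Delta$. For $U\subseteq V$ let $e(U)$ be the number of edges inside $U$ and let $\partial U$ be the set of edges leaving $U$. We write $m(U)=e(U)+|\partial U|$ for the number of edges meeting $U$, and $d(U)=2e(U)+|\partial U|$ for the sum of the degrees in $U$.

Put $w=e^\beta-1>0$. The partition function with $r$ colors is
\[
Z_G(r,w)=\sum_{\sigma\in[r]^V}\ \prod_{uv\in E}\big(1+w\one_{\sigma_u=\sigma_v}\big)=\sum_{\omega\subseteq E}w^{|\omega|}r^{c(\omega)},
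\]
where $c(\omega)$ is the number of components, or \emph{clusters}, of $(V,\omega)$. We write $Z_G=Z_G(q,w)$. The terms of the last sum, with $r=q$, define the random-cluster measure $\phi=\phi_{G,w}$. Edges of $\omega$ are called open. Giving the clusters independent uniform colors produces the Potts measure.

Let $C_v$ be the vertex set of the cluster of $v$, and let $\tau_G(u,v)=\phi(u\in C_v)$. Then
\begin{equation}\label{eq:agree}
\Pr(\sigma_u=\sigma_v)=\frac1q+\Big(1-\frac1q\Big)\tau_G(u,v),\qquad
\Cov(\one_{\sigma_u=1},\one_{\sigma_v=1})=\frac{q-1}{q^2}\,\tau_G(u,v).
\end{equation}
For $C\subseteq V$ let $W(C)$ be the sum of $w^{|F|}$ over the edge sets $F$ for which $(C,F)$ is a connected subgraph of $G$. For $v\in C$ we have
\begin{equation}\label{eq:cluster}
\phi(C_v=C)=q\,W(C)\,Z_{G-C}/Z_G .
\end{equation}

We use the following standard facts~\cite{Gri}. The measure $\phi$ is \emph{monotonic}: the conditional probability that an edge is open, given the states of any set of other edges, is increasing in those states. This probability is always at least $\theta=w/(q+w)$. Moreover $\phi_{G,w}$ is stochastically increasing in $w$ and in $G$.

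\subsection{The first moment on the random regular graph}

Put
\[
Q=q-1,\qquad \gamma=\Big(\frac{1+w}{1+w/Q}\Big)^{1/2}>1,\qquad h_v=\log Q-\deg(v)\log\gamma,\qquad h=\log Q-\Delta\log\gamma .
\]
Then $h_v\ge h$, and solving $\gamma^\Delta=Q$ for $w$ shows that
\[
h>0\quad\Longleftrightarrow\quad\beta<\bo .
\]

Let $S$ be the set of vertices of color 1. On a random graph, if the other $Q$ colors are equally represented, then to exponential order an edge inside $V\setminus S$ contributes its mean weight $1+w/Q$ to the first moment. This suggests defining, for any graph,
\begin{equation}\label{eq:Y}
Y_G(z)=\sum_{S\subseteq V}z^{|S|}(1+w)^{e(S)}\,Q^{|V\setminus S|}(1+w/Q)^{e(V\setminus S)} .
\end{equation}
With $a=\big((1+w)(1+w/Q)\big)^{-1/2}<1$, the identities $e(V\setminus S)=|E|-m(S)$ and $2e(S)=d(S)-|\partial S|$ give
\begin{equation}\label{eq:ising}
Y_G(z)=Q^{|V|}(1+w/Q)^{|E|}\sum_{S\subseteq V}a^{|\partial S|}\prod_{v\in S}ze^{-h_v}.
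\end{equation}
This is a ferromagnetic Ising model. On a regular graph at $z=1$ it is symmetric under $S\mapsto V\setminus S$ exactly when $\beta=\bo$.

\subsection{Approximation schemes}

An FPTAS for a family of graphs is a deterministic algorithm that, given $G$ in the family and $\delta\in(0,1)$, outputs a number within a factor $e^{\delta}$ of $Z_G$ in time polynomial in $|V|/\delta$. The parameters $q,\Delta$ and $w$ are fixed, and $w$ is rational. We use Barvinok's interpolation method~\cite[Section~2.2]{Bar} with the algorithm of Patel and Regts~\cite{PR}.

\begin{fact}\label{fact:interp}
Let $\cG$ be a family of graphs of maximum degree at most $\Delta$. Suppose there is $\eps>0$ such that $Z_G(q,x)\ne0$ for all $G\in\cG$ and all complex $x$ within distance $\eps$ of $[0,w]$. Then there is an FPTAS for $Z_G(q,w)$ on $\cG$.
\end{fact}

\subsection{Main results}\label{sec:main}

\begin{theorem}\label{thm:norm}
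Let $\beta<\bo$. For every graph $G$ of maximum degree at most $\Delta$ and every $t\in\R^V$,
\[
\sum_{u,v\in V}\tau_G(u,v)\,t_ut_v\le\frac{q}{h^2}\sum_{v\in V}t_v^2 .
\]
\end{theorem}

Taking $t\equiv1$ and using~\eqref{eq:agree} gives Theorem~\ref{thm:simple} with $K=1/h^2$. It also shows that the largest cluster has expected size $O(\sqrt{|V|})$.

\begin{corollary}\label{cor:Zd}
Let $\beta<\bo$ and let $G$ be a subgraph of a finite vertex-transitive graph of degree at most $\Delta$. Then $\E|C_v|\le q/h^2$ for every $v$. In particular, for $d\ge2$ the critical inverse temperature of the $q$-color Potts model on $\Z^d$ is at least $\bo(q,2d)$.
\end{corollary}

\begin{theorem}\label{thm:alg}
There is an FPTAS for $Z_G$ in each of the following cases.
\begin{enumerate}
\item[(i)] $\beta<\bo$, and $G$ is a subgraph of a finite vertex-transitive graph of degree at most $\Delta$.
\item[(ii)] $\beta<\bo$, and $G$ has maximum degree at most $\Delta$ and girth at least a constant $g(q,\Delta,\beta)$.
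\item[(iii)] $G$ is any graph of maximum degree at most $\Delta$, and
\begin{equation}\label{eq:cond}
\big(1+e^{-\beta/2}\big)\Big(\frac{1+w}{1+w/q}\Big)^{\Delta/2}<q .
\end{equation}
\end{enumerate}
\end{theorem}

In case (i) the algorithm does not need to know the vertex-transitive graph.

Condition~\eqref{eq:cond} holds whenever $\beta<\frac2\Delta\log\frac q2$. To compare this with $\bo$, let $w_o=e^{\bo}-1$. Since $Q^{2/\Delta}-1\le\frac2\Delta(Q-1)$, we have
\[
\bo=\frac2\Delta\log Q+\log\Big(1+\frac{w_o}Q\Big),\qquad
\frac{w_o}{Q}=\frac{Q^{2/\Delta}-1}{Q-Q^{2/\Delta}}\le\frac2{\Delta-2}\le\frac6\Delta .
\]
So~\eqref{eq:cond} holds for all $\beta<\bo-8/\Delta$, and Theorem~\ref{thm:algsimple} follows. For fixed $\Delta$ and $q\to\infty$ we have $w_o/Q=O(q^{-1/\Delta})$ and $e^{-\bo/2}=O(q^{-1/\Delta})$. Hence~\eqref{eq:cond} holds up to $\bo-O(q^{-1/\Delta})$.

\section{Proof of the main theorems}

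In this section we state the intermediate results and deduce the theorems from them. The first one says that the first moment is a monotone lower bound on every graph. It is elementary, and the inequality $R_r\ge1$ is also the starting point of~\cite{BBC}.

\begin{lemma}\label{lem:first}
For every integer $r\ge1$ the ratio
\[
R_r(U)=\frac{Z_{G[U]}(r,w)}{r^{|U|}(1+w/r)^{e(U)}}
\]
is a nondecreasing function of $U\subseteq V$. Consequently, for $v\in C$,
\begin{equation}\label{eq:upper}
\phi(C_v=C)\le q^{1-|C|}(1+w/q)^{-m(C)}\,W(C).
\end{equation}
\end{lemma}

\begin{proof}
Adding an isolated vertex multiplies the partition function by $r$. Adding an edge $xy$ multiplies it by $1+w\Pr(\sigma_x=\sigma_y)$, which is at least $1+w/r$ by the first identity in~\eqref{eq:agree} with $r$ in place of $q$. This proves monotonicity. Inequality~\eqref{eq:upper} follows from~\eqref{eq:cluster} and $R_q(V)\ge R_q(V\setminus C)$.
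\end{proof}

For $\beta<\bo$ we define the \emph{height function} on $G$ to be the random $k\in\Z^V$ with law
\begin{equation}\label{eq:nu}
\nu(k)\ \propto\ \prod_{v\in V}e^{-h_v|k_v|}\prod_{uv\in E}\kappa(k_u-k_v),
\qquad
\kappa(j)=\gamma^{-|j|}+\frac{w}{q-2}\one_{j=0}.
\end{equation}
The total weight is finite because $h_v\ge h>0$. The next two propositions are proved in Sections~\ref{sec:height} and~\ref{sec:second}.

\begin{proposition}\label{prop:compare}
For all $u,v\in V$ we have $\tau_G(u,v)\le\frac q2\,\E_\nu[k_uk_v]$.
\end{proposition}

\begin{proposition}\label{prop:second}
For all $t\in\R^V$ we have $\E_\nu\big[(\sum_vt_vk_v)^2\big]\le\sum_vt_v^2/(\cosh h-1)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:norm}]
The entries of $\tau_G$ are nonnegative, so we may assume $t\ge0$. Combine the two propositions and use $\cosh h-1\ge h^2/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Zd}]
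On a vertex-transitive graph all row sums $\E|C_v|=\sum_u\tau_G(u,v)$ are equal. Theorem~\ref{thm:norm} with $t\equiv1$ bounds them by $q/h^2$. Passing to a subgraph can only decrease them.

Every box in $\Z^d$ is a subgraph of a torus. By monotone convergence, the free random-cluster measure on $\Z^d$ has finite expected cluster size when $\beta<\bo(q,2d)$. The percolation threshold of this measure is the critical point of the Potts model~\cite[Chapter~5]{Gri}.
\end{proof}

We turn to the algorithms. Let $\cG$ be a family of graphs of maximum degree at most $\Delta$ that is closed under taking subgraphs. We say that $\cG$ has \emph{small clusters at $w$} if there are $\eta,K>0$ such that
\[
\E_{\phi_{G,w}}\,e^{\eta|C_v|}\le K\qquad\text{for all $G\in\cG$ and all vertices $v$ of $G$.}
\]
The same bound then holds at every smaller edge weight. The following two propositions are proved in Sections~\ref{sec:tails} and~\ref{sec:zeros}.

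\begin{proposition}\label{prop:tails}
The family $\cG$ has small clusters at $w$ under any one of these conditions.
\begin{enumerate}
\item[(i)] For some $w'>w$, the expectation of $|C_v|$ under $\phi_{G,w'}$ is bounded uniformly over $G\in\cG$ and $v$.
\item[(ii)] $\beta<\bo$, and all graphs in $\cG$ have girth at least a constant $g(q,\Delta,\beta)$.
\item[(iii)] Condition~\eqref{eq:cond} holds.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:zeros}
If $\cG$ has small clusters at $w$, then there is $\eps>0$ such that $Z_G(q,x)\ne0$ for all $G\in\cG$ and all complex $x$ within distance $\eps$ of $[0,w]$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Each of the three families is closed under taking subgraphs, and has small clusters at $w$ by the corresponding part of Proposition~\ref{prop:tails}. In case (i) we choose $w'\in(w,w_o)$ and use Corollary~\ref{cor:Zd}. Now apply Proposition~\ref{prop:zeros} and Fact~\ref{fact:interp}.
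\end{proof}

\section{Comparison with the height function}\label{sec:height}

Here we prove Proposition~\ref{prop:compare}. We first describe how a single color is split into the heights $1,2,\dots$, and then place both models on a common lattice.

\subsection{Splitting a color}

For $j\in\Z$ put $\pi(j)=(Q-1)Q^{-|j|}$. Then $\pi(0)=q-2$, and $\pi$ restricted to $\{1,2,\dots\}$ is a probability distribution. Multiplying out shows that the weight in~\eqref{eq:nu} is proportional to
\begin{equation}\label{eq:gauge}
\prod_{v\in V}\pi(k_v)\prod_{uv\in E}B(k_u,k_v),\qquad
B(i,l)=\gamma^{|i|+|l|-|i-l|}\Big(1+\frac{w}{Q-1}\one_{i=l}\Big).
\end{equation}
We have $B(0,0)=1+w/(q-2)$. If $i$ and $l$ have opposite signs, or exactly one of them is zero, then $B(i,l)=1$. Also $B(-i,-l)=B(i,l)$, and $B(i,l)>1$ for $i,l\ge1$.

For $j,i\ge1$ define
\[
f_j(i)=\begin{cases}0&i<j,\\ -1&i=j,\\ Q-1&i>j,\end{cases}
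\qquad\qquad
\lambda_j=\frac{\gamma^{2j}}{Q(Q-1)} .
\]

\begin{lemma}\label{lem:expand}
For all $i,l\ge1$ we have $B(i,l)-1=w\big(1+\sum_{j\ge1}\lambda_jf_j(i)f_j(l)\big)$.
\end{lemma}

\begin{proof}
Assume $i\le l$, so that the terms with $j>i$ vanish. The definition of $\gamma$ gives
\[
1+w=\gamma^2(1+w/Q),\qquad w(Q-1)/Q=(1+w)(1-\gamma^{-2}).
\]
Hence the terms with $j<i$ satisfy
\[
1+w+w\sum_{j<i}\lambda_j(Q-1)^2=(1+w)\Big(1+\sum_{j<i}\big(\gamma^{2j}-\gamma^{2j-2}\big)\Big)=(1+w)\gamma^{2i-2}=\gamma^{2i}\Big(1+\frac wQ\Big).
\]
If $i<l$, the term $j=i$ adds $-\gamma^{2i}w/Q$, and the total is $\gamma^{2i}$. If $i=l$, it adds $\gamma^{2i}w/(Q(Q-1))$, and the total is $\gamma^{2i}(1+w/(Q-1))$. In both cases the total is $B(i,l)$.
\end{proof}

Let $(\xi_v)_{v\in V}$ be independent random variables on $\{1,2,\dots\}$ with law $\pi$. For $F\subseteq E$ define
\[
T(F)=\E\prod_{uv\in F}\frac{B(\xi_u,\xi_v)-1}{w}.
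\]

\begin{lemma}\label{lem:T}
$T(F)$ is finite and nondecreasing in $F$.
\end{lemma}

\begin{proof}
Insert Lemma~\ref{lem:expand} and expand the product. This gives $T(F)=\sum_{F'\subseteq F}s(F')$, where
\[
s(F')=\sum_{(j_e)_{e\in F'}}\ \prod_{e\in F'}\lambda_{j_e}\ \prod_{v\in V}\E\prod_{e\in F',\,e\ni v}f_{j_e}(\xi_v).
\]
The expansion converges absolutely. Indeed $\sum_j\lambda_j|f_j(i)f_j(l)|=O(\gamma^{i+l})$, and $\E\gamma^{\Delta\xi_v}<\infty$ because $\gamma^\Delta<Q$.

It suffices to show that every nonempty product of functions $f_j$ has nonnegative mean. Let $j$ be the largest index in the product and let $p\ge1$ be its multiplicity. The product vanishes on $\{\xi_v<j\}$. On $\{\xi_v\ge j\}$ all factors with a smaller index equal $Q-1>0$. Since $\Pr(\xi_v>j\mid\xi_v\ge j)=1/Q$, the mean is a positive multiple of
\[
(-1)^p\,\frac{Q-1}{Q}+\frac{(Q-1)^p}{Q}=\frac{Q-1}{Q}\big((-1)^p+(Q-1)^{p-1}\big).
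\]
This is nonnegative because $Q\ge2$.
\end{proof}

\subsection{A common lattice}

Let $\mathcal L$ be the set of pairs $(D,F)$ in which $D\subseteq V$ and $F$ is a set of edges inside $D$. It is a finite distributive lattice under coordinatewise union and intersection. Let $c(D,F)$ be the number of components of the graph $(D,F)$, and define a probability measure on $\mathcal L$ by
\[
\mu(D,F)\ \propto\ 2^{c(D,F)}\,w^{|F|}\,(q-2)^{|V\setminus D|}\Big(1+\frac w{q-2}\Big)^{e(V\setminus D)} .
\]
This is the model obtained by keeping two colors and replacing the other $q-2$ by their first moment.

The function $c(D,F)=|D|-\mathrm{rank}(F)$, where the rank is taken in the graphic matroid, is supermodular. So is $e(V\setminus D)$, while $|F|$ and $|V\setminus D|$ are modular. Thus $\mu$ is log-supermodular. By the FKG inequality~\cite{FKG}, nondecreasing functions on $\mathcal L$ are positively correlated under $\mu$.

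\begin{proof}[Proof of Proposition~\ref{prop:compare}]
Let $A\subseteq\mathcal L$ be the increasing event that $u$ and $v$ belong to $D$ and lie in the same component of $(D,F)$.

First sample $\omega$ from $\phi$ and color its clusters. Let $D$ be the set of vertices of color 1 or 2, and let $F$ be the set of open edges inside $D$. The weight of $(D,F)$ is $2^{c(D,F)}w^{|F|}Z_{G-D}(q-2,w)$, which is proportional to $\mu(D,F)\,R_{q-2}(V\setminus D)$. The last factor is nonincreasing on $\mathcal L$ by Lemma~\ref{lem:first}. The event $A$ has probability $\frac2q\tau_G(u,v)$ in this experiment, so the FKG inequality gives
\begin{equation}\label{eq:left}
\tfrac2q\,\tau_G(u,v)\le\mu(A).
\end{equation}

Next sample $k$ from $\nu$ and let $D=\{x:k_x\ne0\}$. Put each edge $xy$ with $k_xk_y>0$ into $F$ independently with probability $1-1/B(k_x,k_y)$. By~\eqref{eq:gauge}, the joint weight of $(k,F)$ is
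\[
(q-2)^{|V\setminus D|}\Big(1+\frac w{q-2}\Big)^{e(V\setminus D)}\prod_{x\in D}\pi(|k_x|)\prod_{xy\in F}\big(B(|k_x|,|k_y|)-1\big)\one_{k_xk_y>0}.
\]
Given $(D,F)$ and the absolute values of the heights, the components of $(D,F)$ therefore carry independent uniform signs. Summing over the signs and the absolute values shows that $(D,F)$ has weight proportional to $\mu(D,F)\,T(F)$. By Lemma~\ref{lem:T} and the FKG inequality, $A$ has probability at least $\mu(A)$ in this second experiment. The independence of the signs now gives
\[
\E_\nu[k_uk_v]=\E\big[\,|k_u||k_v|\,\one_A\big]\ge\mu(A).
\]
Together with~\eqref{eq:left} this proves the proposition.
\end{proof}

\section{The second moment of the height function}\label{sec:second}

\begin{proof}[Proof of Proposition~\ref{prop:second}]
The Fourier transform of $\kappa$ is positive:
\[
\hat\kappa(\alpha)=\sum_{j\in\Z}\kappa(j)e^{-ij\alpha}=\frac{1-\gamma^{-2}}{|1-\gamma^{-1}e^{i\alpha}|^2}+\frac w{q-2}>0 .
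\]
For complex $s$ with $|\mathrm{Im}\,s|<h_v$ put
\[
g_v(s)=\sum_{j\in\Z}e^{-h_v|j|+ijs}=\frac{\sinh h_v}{\cosh h_v-\cos s}.
\]
This is positive for real $s$.

Orient the edges arbitrarily. For $\alpha\in[-\pi,\pi]^E$ let $\psi_v(\alpha)$ be the sum of $\alpha_e$ over the edges leaving $v$ minus the sum over the edges entering $v$. Let $t\in\R^V$ satisfy $|t_v|<h$ for all $v$. In~\eqref{eq:nu} write each factor $\kappa$ as a Fourier integral and then sum over $k$. All sums converge absolutely, and we obtain
\begin{equation}\label{eq:fourier}
\E_\nu\,e^{\sum_vt_vk_v}
=\frac{\int\prod_e\hat\kappa(\alpha_e)\prod_vg_v(\psi_v(\alpha)-it_v)\,d\alpha}{\int\prod_e\hat\kappa(\alpha_e)\prod_vg_v(\psi_v(\alpha))\,d\alpha}.
\end{equation}
The real part of $\cos(\psi-it_v)$ is $\cos\psi\cosh t_v$. Therefore, for real $\psi$,
\[
\frac{|g_v(\psi-it_v)|}{g_v(\psi)}\le\frac{\cosh h_v-\cos\psi}{\cosh h_v-\cos\psi\cosh t_v}\le\frac{\cosh h_v-1}{\cosh h_v-\cosh t_v},
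\]
since the middle expression is nondecreasing in $\cos\psi$. The integrand in the denominator of~\eqref{eq:fourier} is positive, so
\[
\E_\nu\,e^{\sum_vt_vk_v}\le\prod_v\frac{\cosh h_v-1}{\cosh h_v-\cosh t_v}.
\]
Now take any $t\in\R^V$, apply this bound to $\eps t$, and let $\eps\to0$. The law of $k$ is symmetric, so there is no term of order $\eps$. Comparing the terms of order $\eps^2$ gives
\[
\E_\nu\Big[\Big(\sum_vt_vk_v\Big)^2\Big]\le\sum_v\frac{t_v^2}{\cosh h_v-1}.
\]
Since $h_v\ge h$, the proposition follows.
\end{proof}

\section{The tail of the cluster size}\label{sec:tails}

Here we prove Proposition~\ref{prop:tails}. Part (i) follows from a known differential inequality. For parts (ii) and (iii) we compare the bound~\eqref{eq:upper} with the law of a cluster in an Ising model, and use only that this law has total mass at most one.

\subsection{From the first moment of the cluster size to its tail}

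We use the following inequality of Hutchcroft~\cite[Proposition~3.1]{Hut}, taken with his parameter $\lambda$ equal to 1. It rests on the decision tree inequality of~\cite{DRT}.

\begin{fact}\label{fact:hut}
For every monotonic measure on $\{0,1\}^E$, every vertex $v$ and every $N\ge1$,
\[
\sum_{e\in E}\Cov\big(\one_{|C_v|\ge N},\one_{e\in\omega}\big)\ \ge\ \frac{1-e^{-1}-\E[1-e^{-|C_v|/N}]}{2\max_u\E[1-e^{-|C_u|/N}]}\ \Pr(|C_v|\ge N).
\]
\end{fact}

\begin{proof}[Proof of Proposition~\ref{prop:tails}(i)]
Let $\chi$ bound $\E|C_u|$ at $w'$, and hence at every edge weight $x\le w'$. For the measure $\phi_{G,x}$, the left side in Fact~\ref{fact:hut} is the derivative of $\phi_{G,x}(|C_v|\ge N)$ with respect to $\log x$. The maximum in the denominator is at most $\chi/N$, so the fraction is at least $N/(4\chi)-1/2$. Integrating from $w$ to $w'$ gives
\[
\phi_{G,w}(|C_v|\ge N)\le(w/w')^{N/(4\chi)-1/2}. \qedhere
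\]
\end{proof}

\subsection{Arbitrary graphs}

\begin{proof}[Proof of Proposition~\ref{prop:tails}(iii)]
Let $b=\sqrt{1+w}=e^{\beta/2}$. For $U\subseteq V$ define
\[
\Lambda(U)=\sum_{S\subseteq U}b^{-|\partial S|}=\sum_{S\subseteq U}b^{-d(S)}(1+w)^{e(S)},
\]
where $\partial S$ and $d(S)$ always refer to the whole graph $G$. Expand $(1+w)^{e(S)}$ as a sum over sets $F$ of edges inside $S$. In $\Lambda(V)$, the pairs $(S,F)$ in which $v\in S$ and the component of $v$ has vertex set $C$ contribute $b^{-d(C)}W(C)\Lambda(V\setminus C)$. Hence
\begin{equation}\label{eq:sub}
\sum_{C\ni v}b^{-d(C)}\,W(C)\,\frac{\Lambda(V\setminus C)}{\Lambda(V)}\le1 .
\end{equation}

The terms of $\Lambda(U)$ are the weights of a ferromagnetic Ising model with no field, in which $S$ is the set of plus spins and all spins outside $U$ are fixed to minus. By Griffiths' inequality, the odds that a vertex $u\in U$ is plus are at most 1. Suppose that $u$ has a neighbor outside $U$. The odds are at most 1 also when the edge to that neighbor is deleted, and restoring it multiplies them by $1/b$. So $\Lambda(U)/\Lambda(U\setminus\{u\})$ is always at most 2, and it is at most $1+1/b$ when $u$ has a neighbor outside $U$.

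Removing the vertices of a connected set $C$ in breadth-first order gives
\[
\Lambda(V)/\Lambda(V\setminus C)\le2(1+1/b)^{|C|}.
\]
Let $r<1$ be the left side of~\eqref{eq:cond} divided by $q$. In~\eqref{eq:upper} we have $m(C)\ge d(C)/2$, and $d(C)\le\Delta|C|$. Therefore
\[
\phi(C_v=C)\le q^{1-|C|}\Big(\frac{1+w}{1+w/q}\Big)^{d(C)/2}b^{-d(C)}W(C)
\le2q\,r^{|C|}\,b^{-d(C)}W(C)\frac{\Lambda(V\setminus C)}{\Lambda(V)}.
\]
By~\eqref{eq:sub} we conclude that $\E\,r^{-|C_v|}\le2q$.
\end{proof}

\subsection{Graphs of large girth}

In this subsection $\beta<\bo$, and the comparison is with the model~\eqref{eq:Y}. For a vertex $u$ of a graph $H$ of maximum degree at most $\Delta$, put
\[
y_{H,u}(z)=Y_H(z)/Y_{H-u}(z).
\]
We first estimate this ratio on trees.

\begin{lemma}\label{lem:tree}
For all sufficiently small $t>0$, every tree $H$ of maximum degree at most $\Delta$ and every vertex $u$ satisfy
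\[
y_{H,u}(e^t)\le q\,(1+w/q)^{\deg u}\,e^{2t/5}.
\]
\end{lemma}

\begin{proof}
We begin by noting that $(\Delta-1)\theta<1$, where $\theta=w/(q+w)$. Indeed, on any graph $\tau_G(x,x')\ge\theta^{\mathrm{dist}(x,x')}$. On a $\Delta$-regular graph of girth greater than $2j$, every row sum of $\tau_G$ is thus at least $\sum_{i\le j}((\Delta-1)\theta)^i$. Such graphs exist for every $j$, and Theorem~\ref{thm:norm} bounds their average row sum independently of $j$.

Consider a rooted tree in which each vertex has at most $\Delta-1$ children. Let $\rho$ be the probability that the root lies in $S$ under the weights~\eqref{eq:Y} with $z=e^t$. If $\rho_1,\rho_2,\dots$ are the corresponding probabilities for the subtrees of its children, then
\[
\frac{\rho}{1-\rho}=\frac{e^t}{Q}\prod_i\frac{1+w\rho_i}{1+w(1-\rho_i)/Q}.
\]
Each factor in the product is increasing in $\rho_i$ and equals 1 at $\rho_i=1/q$. By induction $\rho\ge1/q$.

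Let $\Psi(s,t)$ be the value of $\rho$ when there are $\Delta-1$ children, all with $\rho_i=s$. Then $\Psi(1/q,0)=1/q$, and
\[
\frac{\partial\Psi}{\partial s}(1/q,0)=(\Delta-1)\,\frac{Q}{q^2}\cdot\frac{w+w/Q}{1+w/q}=(\Delta-1)\theta<1 .
\]
So there is a constant $L$ with $\Psi(1/q+Lt,t)\le1/q+Lt$ for all small $t>0$. By induction $\rho\le1/q+Lt$ on every such tree.

Apply this to the components of $H-u$, rooted at the neighbors of $u$. We get
\[
y_{H,u}(e^t)=e^t\prod_i(1+w\rho_i)+Q\prod_i\big(1+w(1-\rho_i)/Q\big)
=q(1+w/q)^{\deg u}\big(1+t/q+O(t^2)\big),
\]
because the terms linear in $\rho_i-1/q$ cancel between the two products. The implied constant does not depend on $H$, and $1/q<2/5$.
\end{proof}

Next we show that $y_{H,u}$ is nearly determined by a bounded neighborhood of $u$. The passage from absence of zeros to locality follows~\cite{Reg}. We use the Lee--Yang theorem~\cite{LY} in the following form: for $0\le a\le1$, the polynomial $P=\sum_Sa^{|\partial S|}\prod_{x\in S}z_x$ has no zero with all $|z_x|<1$.

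\begin{lemma}\label{lem:local}
There is a constant $M=M(q,\Delta,\beta)$ with the following property. Let $H'$ be the subgraph of $H$ induced by the ball of radius $R+1$ about $u$. Then for $0\le t\le h/4$,
\[
|y_{H,u}(e^t)-y_{H',u}(e^t)|\le Me^{-hR/4}.
\]
\end{lemma}

\begin{proof}
Let $|z|\le e^{h/2}$. By~\eqref{eq:ising}, $Y_{H-u}(z)$ is a constant multiple of the polynomial $P$ of the graph $H-u$, evaluated at variables of modulus at most $r=e^{-h/2}$. In particular it is nonzero.

Fix a vertex $x$ and write $P=P_0+z_xP_1$. Since $P$ is nonzero for every $|z_x|<1$, we have $P_0\ne0$ and $|P_1|\le|P_0|$. Hence $|P_0/P|\le1/(1-r)$. Setting variables to zero one at a time, we see that the sets $S$ avoiding a given set $A$ have total normalized weight of modulus at most $(1-r)^{-|A|}$. Now $y_{H,u}(z)$ is the average, under the normalized weights of $H-u$, of
\[
z\prod_{x\sim u}\big(1+w-w\one_{x\notin S}\big)+Q\prod_{x\sim u}\big(1+(w/Q)\one_{x\notin S}\big).
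\]
Expanding the products shows that $y_{H,u}$ is analytic and bounded on the disc $|z|\le e^{h/2}$, with a bound $M/2$ that depends only on $q,\Delta,\beta$. The same holds for $H'$.

In $Y_H(z)/Y_H(0)$ the set $S$ has weight $(z/Q)^{|S|}(1+w)^{e(S)}(1+w/Q)^{-m(S)}$, which is multiplicative over the components of $H[S]$. Give each vertex its own variable and expand the logarithm. By multiplicativity, the coefficient of a monomial vanishes unless its support is connected. It depends only on the edges that meet the support. The coefficients for $H$ and $H-u$ therefore differ only when the support contains $u$ or a neighbor of $u$.

It follows that the Taylor coefficients of $y_{H,u}$ at 0, up to order $R$, depend only on the ball of radius $R+1$ about $u$. So $y_{H,u}-y_{H',u}$ vanishes to order at least $R$ at 0 and is bounded by $M$ on the disc. The Schwarz lemma completes the proof.
\end{proof}

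\begin{proof}[Proof of Proposition~\ref{prop:tails}(ii)]
Fix $t\in(0,h/4]$ for which Lemma~\ref{lem:tree} holds. Choose $R$ with $Me^{-hR/4}\le e^{t/2}-e^{2t/5}$, and let $g=2R+4$. In a graph of girth at least $g$, every ball of radius $R+1$ induces a tree. By the two lemmas, every subgraph $H$ of $G\in\cG$ satisfies
\[
y_{H,u}(e^t)\le q(1+w/q)^{\deg_Hu}e^{t/2}.
\]
Deleting the vertices of a set $C$ one at a time gives
\[
Y_G(e^t)/Y_{G-C}(e^t)\le q^{|C|}(1+w/q)^{m(C)}e^{t|C|/2}.
\]
Expanding $(1+w)^{e(S)}$ in~\eqref{eq:Y}, exactly as for~\eqref{eq:sub}, we obtain
\[
\sum_{C\ni v}e^{t|C|}\,W(C)\,\frac{Y_{G-C}(e^t)}{Y_G(e^t)}\le1 .
\]
The last two inequalities and~\eqref{eq:upper} give $\E\,e^{t|C_v|/2}\le q$.
\end{proof}

\section{Absence of zeros}\label{sec:zeros}

Here we prove Proposition~\ref{prop:zeros}. Fix $G\in\cG$. For $U\subseteq V$ write $Z_U(x)=Z_{G[U]}(q,x)$, and let $\phi_U$ be the random-cluster measure on $G[U]$. We treat a disc about the origin first.

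\begin{lemma}\label{lem:disc}
If $|x|\le1/(3\Delta^2)$, then $Z_V(x)\ne0$.
\end{lemma}

\begin{proof}
We show by induction on $|U|$ that $|Z_U(x)|\ge|Z_{U\setminus\{v\}}(x)|>0$ for all $v\in U$. Splitting off the cluster $(C,F)$ of $v$ gives
\[
\frac{Z_U(x)}{q\,Z_{U\setminus\{v\}}(x)}-1=\sum_{(C,F):\,F\ne\emptyset}x^{|F|}\,\frac{Z_{U\setminus C}(x)}{Z_{U\setminus\{v\}}(x)} .
\]
The ratios on the right have modulus at most 1 by induction. A connected subgraph with $j$ edges that contains $v$ is traced by a walk of length $2j$ from $v$, so there are at most $\Delta^{2j}$ of them. The right side thus has modulus at most $\sum_{j\ge1}3^{-j}=1/2$. Since $q\ge3$, the claim follows.
\end{proof}

Away from the origin we use a coupling that involves only deletions.

\begin{lemma}\label{lem:couple}
Fix a real edge weight $x>0$ and let $v\in U$. There is a coupling of $\omega\sim\phi_U$ and $\omega'\sim\phi_{U\setminus\{v\}}$ with the following property, where $C$ is the cluster of $v$ in $\omega$. We have $\omega'\subseteq\omega$. Given $C$ and the states in both configurations of the edges meeting $C$, the two configurations agree on the remaining edges and have law $\phi_{U\setminus C}$ there.
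\end{lemma}

\begin{proof}
The law of $\omega'$ is $\phi_U$ conditioned on all edges at $v$ being closed. First reveal the edges at $v$. Then, as long as some unrevealed edge meets the part of the $\omega$-cluster of $v$ found so far, reveal such an edge in both configurations. Use the conditional probabilities given the earlier edges and a common uniform random variable. By monotonicity, $\omega'\subseteq\omega$ holds on the revealed edges at every step.

At the end, the revealed edges are those meeting $C$, and all edges leaving $C$ are closed in both configurations. Both conditional laws on the remaining edges are then $\phi_{U\setminus C}$, and we sample those edges identically.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:zeros}]
Let $\eta$ and $K$ be as in the definition of small clusters, and put
\[
\rho=1-e^{-\eta/3},\qquad\eps_0=\frac{\eta}{3\Delta}\min\Big\{1,\frac{\rho}{K}\Big\}.
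\]
Fix a real $x\in(0,w]$ and a complex $\zeta$ with $|\zeta|\le\eps_0$. Define
\[
M(U)=Z_U(xe^\zeta)/Z_U(x)=\E_{\phi_U}\,e^{\zeta|\omega|}.
\]
We prove by induction on $|U|$ that $M(U)\ne0$ and that
\begin{equation}\label{eq:ind}
\Big|\frac{M(U)}{M(U\setminus\{v\})}-1\Big|\le\rho\qquad\text{for all }v\in U .
\end{equation}
We start from $M(\emptyset)=1$. Since $\rho<1$, it is enough to establish~\eqref{eq:ind} at each step.

Take the coupling of Lemma~\ref{lem:couple}. Let $j$ and $j'$ be the numbers of open edges inside $C$ in $\omega$ and $\omega'$, so that $0\le j'\le j\le\Delta|C|$. Then
\[
M(U)-M(U\setminus\{v\})=\E\big[(e^{\zeta j}-e^{\zeta j'})\,M(U\setminus C)\big].
\]
Applying the induction hypothesis $|C|-1$ times gives
\[
|M(U\setminus C)|\le e^{\eta|C|/3}\,|M(U\setminus\{v\})|.
\]
Also $|e^{\zeta j}-e^{\zeta j'}|\le\eps_0\Delta|C|\,e^{\eta|C|/3}$ and $|C|\le(3/\eta)e^{\eta|C|/3}$. Therefore
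\[
\Big|\frac{M(U)}{M(U\setminus\{v\})}-1\Big|\le\frac{3\eps_0\Delta}{\eta}\,\E\,e^{\eta|C|}\le\frac{3\eps_0\Delta K}{\eta}\le\rho .
\]
Here we used that $G[U]\in\cG$ and $x\le w$. This completes the induction.

We have shown that $Z_V$ has no zero of the form $xe^\zeta$ with $0<x\le w$ and $|\zeta|\le\eps_0$. Together with the disc of Lemma~\ref{lem:disc}, these points cover a neighborhood of $[0,w]$ that does not depend on $G$.
\end{proof}

\begin{remark}
In each case of Theorem~\ref{thm:alg} one can also sample from the Potts measure, to total variation distance $\delta$, in time polynomial in $|V|/\delta$. The cluster of a vertex has size $O(\log(|V|/\delta))$ except with probability $\delta/(2|V|)$. There are polynomially many connected subgraphs of that size containing the vertex, and the FPTAS approximates the probability~\eqref{eq:cluster} of each possible cluster. One draws the cluster, gives it a uniform color, deletes it, and repeats on the remaining graph.
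\end{remark}

\begin{thebibliography}{99}\small

\bibitem{Bar} A. Barvinok. \emph{Combinatorics and Complexity of Partition Functions}. Springer, 2016.

\bibitem{BBC} F. Bencs, M. Borb\'enyi and P. Csikv\'ari. Random cluster model on regular graphs. \emph{Comm. Math. Phys.} 399, 2023.

\bibitem{BC} M. Biskup and L. Chayes. Rigorous analysis of discontinuous phase transitions via mean-field bounds. \emph{Comm. Math. Phys.} 238, 2003.

\bibitem{BGPZ} A. Blanca, R. Gheissari, H. Park and X. Zhang. Rapid mixing of Potts Glauber dynamics throughout uniqueness. arXiv:2610.42059, 2026.

\bibitem{BGP} M. Bordewich, C. Greenhill and V. Patel. Mixing of the Glauber dynamics for the ferromagnetic Potts model. \emph{Random Structures Algorithms} 48, 2016.

\bibitem{BCHPT} C. Borgs, J. Chayes, T. Helmuth, W. Perkins and P. Tetali. Efficient sampling and counting algorithms for the Potts model on $\Z^d$ at all temperatures. \emph{Random Structures Algorithms} 63, 2023.

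\bibitem{CDFKPY} C. Carlson, E. Davies, N. Fraiman, A. Kolla, A. Potukuchi and C. Yap. Algorithms for the ferromagnetic Potts model on expanders. \emph{FOCS}, 2022.

\bibitem{CDKPR} M. Coulson, E. Davies, A. Kolla, V. Patel and G. Regts. Statistical physics approaches to Unique Games. \emph{CCC}, 2020.

\bibitem{DMSS} A. Dembo, A. Montanari, A. Sly and N. Sun. The replica symmetric solution for Potts models on $d$-regular graphs. \emph{Comm. Math. Phys.} 327, 2014.

\bibitem{DRT} H. Duminil-Copin, A. Raoufi and V. Tassion. Sharp phase transition for random-cluster and Potts models via decision trees. \emph{Ann. of Math.} 189, 2019.

\bibitem{FKG} C. M. Fortuin, P. W. Kasteleyn and J. Ginibre. Correlation inequalities on some partially ordered sets. \emph{Comm. Math. Phys.} 22, 1971.

\bibitem{FP} J. Fr\"ohlich and Y. M. Park. Correlation inequalities and the thermodynamic limit for classical and quantum continuous systems. \emph{Comm. Math. Phys.} 59, 1978.

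\bibitem{GSVY} A. Galanis, D. \v{S}tefankovi\v{c}, E. Vigoda and L. Yang. Ferromagnetic Potts model: refined \#BIS-hardness and related results. \emph{SIAM J. Comput.} 45, 2016.

\bibitem{GJ} L. A. Goldberg and M. Jerrum. Approximating the partition function of the ferromagnetic Potts model. \emph{J. ACM} 59, 2012.

\bibitem{Gri} G. Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.

\bibitem{Hag} O. H\"aggstr\"om. The random-cluster model on a homogeneous tree. \emph{Probab. Theory Related Fields} 104, 1996.

\bibitem{HJP} T. Helmuth, M. Jenssen and W. Perkins. Finite-size scaling, phase coexistence, and algorithms for the random cluster model on random graphs. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 59, 2023.

\bibitem{Hut} T. Hutchcroft. New critical exponent inequalities for percolation and the random cluster model. \emph{Probab. Math. Phys.} 1, 2020.

\bibitem{JS} M. Jerrum and A. Sinclair. Polynomial-time approximation algorithms for the Ising model. \emph{SIAM J. Comput.} 22, 1993.

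\bibitem{LY} T. D. Lee and C. N. Yang. Statistical theory of equations of state and phase transitions II. \emph{Phys. Rev.} 87, 1952.

\bibitem{LSS} J. Liu, A. Sinclair and P. Srivastava. Correlation decay and partition function zeros: algorithms and phase transitions. \emph{SIAM J. Comput.}, special section for FOCS 2019.

\bibitem{MWW} E. Mossel, D. Weitz and N. Wormald. On the hardness of sampling independent sets beyond the tree threshold. \emph{Probab. Theory Related Fields} 143, 2009.

\bibitem{Nar} I. Narang. The C-3PO framework: algorithms for \#BIS-hard problems on graphs with low threshold rank or high girth. arXiv:2610.42011, 2026.

\bibitem{PR} V. Patel and G. Regts. Deterministic polynomial-time approximation algorithms for partition functions and graph polynomials. \emph{SIAM J. Comput.} 46, 2017.

\bibitem{RSD} O. Regev and N. Stephens-Davidowitz. An inequality for Gaussians on lattices. \emph{SIAM J. Discrete Math.} 31, 2017.

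\bibitem{Reg} G. Regts. Absence of zeros implies strong spatial mixing. \emph{Probab. Theory Related Fields} 186, 2023.

\bibitem{ShaoShi} S. Shao and K. Shi. Coupling independence implies zero-freeness. arXiv:2610.12456, 2026.

\bibitem{Sly} A. Sly. Computational transition at the uniqueness threshold. \emph{FOCS}, 2010.

\bibitem{SS} A. Sly and N. Sun. Counting in two-spin models on $d$-regular graphs. \emph{Ann. Probab.} 42, 2014.

\bibitem{W06} D. Weitz. Counting independent sets up to the tree threshold. \emph{STOC}, 2006.

\end{thebibliography}

\end{document}
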